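\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem-nn}{Theorem}
\newtheorem*{theorem-main}{Main Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dfn}[1]{\textbf{#1}}
\newcommand{\acts}{\curvearrowright}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Dir}{\mathcal{D}}
\newcommand{\es}{\varnothing}

\begin{document}
\title{Borel actions of amenable groups are hyperfinite}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that every Borel action of a countable amenable group generates a hyperfinite
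  equivalence relation. This answers a question of Weiss from 1984. As an application, we classify
  the free non-smooth Borel actions of non-discrete unimodular amenable locally compact groups up
  to Lebesgue orbit equivalence.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

The subject of this paper is the orbit structure of Borel actions of amenable groups. A Borel
equivalence relation on a standard Borel space is \dfn{hyperfinite} if it is the union of an
increasing sequence of Borel equivalence relations with finite classes. By the work of B.~Weiss
\cite{Weiss} and of T.~Slaman and J.~Steel \cite{SlamanSteel}, these are exactly the orbit
equivalence relations of single Borel automorphisms. R.~Dougherty, S.~Jackson, and A.~S.~Kechris
\cite{DJK} classified them up to isomorphism.

Hyperfiniteness is also what makes cross sections useful in the theory of flows. A cross section of
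a Borel flow carries a first return map, so its equivalence relation is hyperfinite. K.~Slutsky
\cite{SlutskyRegular} combined this fact with his construction of regular cross sections to
classify free Borel flows up to Lebesgue orbit equivalence. For a general amenable group there is
no return map, and it has not been known whether the relation is hyperfinite, even when the group
is countable. The introduction of \cite{SlutskyRegular} gives this problem as an example of the
distance between ergodic theory and Borel dynamics.

\subsection{Known results}
\label{sec:known-results}

In the presence of a measure the answer was found by D.~S.~Ornstein and Weiss \cite{OW}; see also
\cite{CFW}.

\begin{theorem-nn}[Ornstein--Weiss]
  Let a countable amenable group act in a Borel way on a standard probability space. The orbit
  equivalence relation is hyperfinite on an invariant set of full measure.
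\end{theorem-nn}

Weiss \cite{Weiss} asked whether the null set can be dispensed with, and showed that it can for
\( \mathbb{Z}^{d} \). Jackson, Kechris, and A.~Louveau \cite{JKL} treated finitely generated groups
of polynomial growth, S.~Gao and Jackson \cite{GaoJackson} abelian groups, and S.~Schneider and
B.~Seward \cite{SchneiderSeward} locally nilpotent groups. Exponential growth was first reached in
\cite{CJMST}, by means of Borel asymptotic dimension.

\begin{theorem-nn}[Conley--Jackson--Marks--Seward--Tucker-Drob]
  All Borel actions of polycyclic groups, and all free Borel actions of the lamplighter group
  \( \mathbb{Z}_{2} \wr \mathbb{Z} \), are hyperfinite.
\end{theorem-nn}

A parallel line of work replaces groups by graphs. A.~Bernshteyn and J.~Yu \cite{BernshteynYu}
proved that Borel graphs of polynomial growth are hyperfinite. J.~Greb\'ik, A.~Marks,
V.~Rozho\v{n}, and F.~Shinko \cite{GMRS} extended this to growth \( \exp(O(r^{\gamma})) \) with
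\( \gamma \approx 0.15 \); they name \( \mathbb{Z} \wr \mathbb{Z} \) as the next test case for
Weiss's question. For arbitrary amenable groups, P.~Naryshkin and A.~Vaccaro
\cite{NaryshkinVaccaro} gave a positive answer when the orbit relation is treeable. G.~Elek and
\'A.~Tim\'ar introduced uniform Borel amenability in \cite{ElekTimarUBA}, and in
\cite{ElekTimarAF}, building on E.~Glasner and C.~Liu \cite{GlasnerLiu}, they constructed Borel
F{\o}lner tilings for free actions of finitely generated amenable groups. These tilings are not
asserted to be nested and do not yield hyperfiniteness.

\subsection{Main Theorem}
\label{sec:main-theorem}

We answer Weiss's question affirmatively. The group need not be finitely generated, and the action
need not be free.

\begin{theorem-main}[see Theorem \ref{thm:main}]
  The orbit equivalence relation of any Borel action of a countable amenable group on a standard
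  Borel space is hyperfinite.
\end{theorem-main}

A non-amenable countable group always has a Borel action which is not hyperfinite \cite{JKL}, so
this property characterizes amenability. The proof uses the group only through a uniform Reiter
condition, and it gives the following as well.

\begin{theorem-nn}[see Theorem \ref{thm:main} and Proposition \ref{prop:examples}]
  The following generate hyperfinite equivalence relations:
  \begin{enumerate}[(i)]
  \item increasing unions of uniformly Borel amenable graphs of bounded degree;
  \item topologically amenable actions of countable groups on compact metrizable spaces.
  \end{enumerate}
\end{theorem-nn}

The first item covers Borel graphs of uniformly subexponential growth. The second one contains the
theorem of T.~Marquis and M.~Sabok \cite{MarquisSabok} on boundary actions of hyperbolic groups.

Returning to cross sections, we extend the classification obtained in \cite{SlutskyRegular} for
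\( \mathbb{R} \) and in \cite{SlutskyLOE} for \( \mathbb{R}^{d} \). Locally compact groups are
always assumed to be second countable.

\begin{theorem-nn}[see Theorems \ref{thm:lcsc} and \ref{thm:loe}]
  Every Borel action of an amenable locally compact group has a cross section on which the orbit
  equivalence relation is hyperfinite. For free non-smooth Borel actions of non-discrete unimodular
  amenable locally compact groups, the number of ergodic invariant probability measures is a
  complete invariant of Lebesgue orbit equivalence.
\end{theorem-nn}

\subsection{Almost every orbit versus every orbit}
\label{sec:almost-every}

Amenability provides finite equivalence relations which separate a given pair of points with small
probability. When a measure is fixed, the Borel--Cantelli Lemma does the rest. Without a measure
one has to deal with the points that stay close to the boundary at every stage. The methods of
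\cite{GaoJackson}, \cite{CJMST}, and \cite{GMRS} handle them by bounding the dimension of the orbits
at each scale. An amenable group may have infinite asymptotic dimension, and its F{\o}lner sets may
grow arbitrarily fast, so we do not try to cover the whole space at any one scale. At each scale we
cover only a part of it, by twelve families of well separated finite sets. Which part is covered is
decided by looking at all the larger scales, and the rule is designed so that every point is
covered infinitely often.

Uniformity and bounded degrees are used throughout. We make no claim about arbitrary increasing
unions of hyperfinite relations, or about arbitrary amenable equivalence relations.

\medskip

Section \ref{sec:basic} fixes the setting, and Section \ref{sec:overview} outlines the argument.
Section \ref{sec:local-lemma} contains a Borel version of the Local Lemma, and Section
\ref{sec:energy} an energy estimate. The two are combined in Section \ref{sec:counters}. The Main
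Theorem is proved in Section \ref{sec:every-orbit}, and Section \ref{sec:loe} deals with locally
compact groups.

\section{Basic concepts}
\label{sec:basic}

Throughout, \( X \) is a standard Borel space with a fixed Borel linear order, \( \|\cdot\| \) is
the \( \ell^{1} \)-norm, and \( \chi_{A} \) is the characteristic function of \( A \). We use the
Luzin--Novikov Theorem \cite[18.10]{Kechris} without further comment. We also use the facts that a
Borel graph of bounded degree has a proper Borel coloring with finitely many colors and a Borel
maximal independent set \cite[Section 4]{KST}.

\subsection{Controlled sets}
\label{sec:controlled}

For \( R, S \subseteq X^{2} \) we write \( R[x] = \{y : (x,y) \in R\} \),
\( R[A] = \bigcup_{x \in A} R[x] \), and let \( RS \) be the composition, \( (RS)[x] = S[R[x]] \).
An \dfn{entourage} is a reflexive symmetric Borel relation \( G \subseteq X^{2} \) with
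\( \sup_{x} |G[x]| < \infty \). We view it as a graph of bounded degree.

\begin{definition}
  \label{def:filtration}
  A \dfn{filtration} of an equivalence relation \( E \) on \( X \) is a sequence of entourages
  \( (G_{n})_{n \ge 1} \) such that \( G_{n}G_{n} \subseteq G_{n+1} \) and
  \( E = \bigcup_{n} G_{n} \). A subset of \( X^{2} \) is \dfn{controlled} if it is contained in
  some \( G_{n} \). The filtration is \dfn{uniformly amenable} if for every \( n \) and every
  \( \epsilon > 0 \) there is a Borel function \( (x,z) \mapsto p_{x}(z) \ge 0 \) on \( X^{2} \)
  with controlled support such that
  \[ \|p_{x}\| = 1 \textrm{ for all } x \in X \quad \textrm{and} \quad
  \|p_{x} - p_{y}\| < \epsilon \textrm{ for all } (x,y) \in G_{n}. \]
\end{definition}

Controlled sets are closed under finite unions and compositions. A Borel graph \( G \) of bounded
degree is uniformly Borel amenable in the sense of \cite{ElekTimarUBA} if for each
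\( \epsilon > 0 \) there are such vectors \( p_{x} \), supported in \( G \)-balls of a common
radius, with \( \|p_{x} - p_{y}\| < \epsilon \) along the edges of \( G \).

\begin{proposition}
  \label{prop:examples}
  The equivalence relation generated by any of the following has a uniformly amenable filtration:
  \begin{enumerate}[(i)]
  \item a Borel action of a countable amenable group;
  \item a topologically amenable action of a countable group on a compact metrizable space;
  \item an increasing sequence of uniformly Borel amenable graphs of bounded degree.
  \end{enumerate}
\end{proposition}

\begin{proof}
  For an action \( \Gamma \acts X \), exhaust \( \Gamma \) by finite symmetric sets
  \( S_{n} \ni 1 \) with \( S_{n}^{2} \subseteq S_{n+1} \), and let \( G_{n}[x] = S_{n}x \). In the
  first case take a finite \( \Phi \subseteq \Gamma \) with
  \( |\Phi g \mathbin{\triangle} \Phi| < \epsilon |\Phi| \) for all \( g \in S_{n} \), and let
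  \( p_{x} \) be the image of the uniform measure on \( \Phi \) under \( h \mapsto hx \). In the
  second case there is a continuous map \( x \mapsto m_{x} \in \mathrm{Prob}(\Gamma) \) with
  \( \|g m_{x} - m_{gx}\| < \epsilon \) for all \( x \) and all \( g \in S_{n} \), and by
  compactness it can be chosen with all \( m_{x} \) supported in one finite set. Let \( p_{x} \) be
  the image of \( m_{x} \) under \( h \mapsto h^{-1}x \). In the third case let \( G_{n} \) consist
  of the pairs at distance at most \( 2^{n} \) in the \( n \)th graph.
\end{proof}

\medskip
{\it Until the end of Section \ref{sec:every-orbit} we fix an equivalence relation \( E \) with a
  uniformly amenable filtration \( (G_{n}) \).}
\medskip

\begin{definition}
  \label{def:scattered}
  Let \( G \) be a controlled entourage. The \dfn{\( G \)-components} of a set \( A \subseteq X \)
  are the classes of the equivalence relation on \( A \) generated by \( G \cap A^{2} \). A Borel
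  set \( A \) is \dfn{\( G \)-scattered} if this equivalence relation is controlled.
\end{definition}

In other words, a scattered set falls into uniformly bounded pieces with no edges of \( G \) between
them. Borel subsets of \( G \)-scattered sets are \( G \)-scattered.

\subsection{Random partitions}
\label{sec:random-partitions}

Amenability enters the proof only through the next lemma and its corollary. The construction is the
correlated sampling of A.~Broder \cite{Broder}; closely related statements appear in
\cite{ElekUniform, ElekTimarUBA}.

\begin{lemma}
  \label{lem:sampling}
  Let \( G \) be a controlled entourage and let \( 0 < \delta < 1 \). There are a finite set
  \( \Sigma \), a controlled entourage \( H \), and a Borel rule which assigns to each
  \( x \in X \) and each labeling \( \omega : H[x] \to \Sigma \) a point
  \( \tau_{\omega}(x) \in H[x] \), with the following property. For every \( x \), if the points of
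  \( (GH)[x] \) are labeled independently and uniformly, then \( \tau_{\omega} \) is constant on
  \( G[x] \) with probability at least \( 1 - \delta \).
\end{lemma}

\begin{proof}
  Let \( D \) bound the sizes of the sets \( G[x] \) and put \( \epsilon = \delta/(12D) \). Take
  \( (p_{x}) \) as in Definition \ref{def:filtration} for \( G \) and \( \epsilon \), and a
  controlled entourage \( H \) containing its support. Pick an integer \( L \) such that
  \( |H[x]| \le \epsilon L \) for all \( x \), and set
  \[ A_{x} = \bigl\{ (z,i) \in X \times \{1, \ldots, L\} : i \le L p_{x}(z) \bigr\}. \]
  Then \( L/2 \le |A_{x}| \le L \), and \( |A_{x} \mathbin{\triangle} A_{y}| \le 3\epsilon L \) for
  \( y \in G[x] \). If \( U_{x} \) and \( I_{x} \) denote the union and the intersection of the
  sets \( A_{y} \), \( y \in G[x] \), then
  \[ |U_{x} \setminus I_{x}| \le 3D\epsilon L \le \frac{\delta}{2}\, |U_{x}|. \]
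  Let \( \Sigma = \{1, \ldots, q\}^{L} \), where \( q \ge 2(DL)^{2}/\delta \). A labeling then
  attaches a number to each pair \( (z,i) \). Let \( \tau_{\omega}(x) \) be the first coordinate of
  the element of \( A_{x} \) with the smallest number, ties being broken by the order on \( X \).
  With probability at least \( 1 - \delta/2 \) the numbers on \( U_{x} \) are distinct. Given this,
  the position of the smallest one is uniformly distributed in \( U_{x} \). When it belongs to
  \( I_{x} \), the map \( \tau_{\omega} \) is constant on \( G[x] \).
\end{proof}

We say that \( x \) is \dfn{safe} for \( \omega \) if \( \tau_{\omega} \) is constant on
\( G[x] \). For a Borel labeling \( \omega : X \to \Sigma \), the relation
\( \tau_{\omega}(x) = \tau_{\omega}(y) \) is a Borel equivalence relation contained in \( HH \). In
particular, {\it the set of safe points is \( G \)-scattered.}

\begin{corollary}
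  \label{cor:partitions}
  For every controlled entourage \( G \) and every \( \delta > 0 \) there is a finite list
  \( F_{1}, \ldots, F_{n} \) of controlled Borel equivalence relations on \( X \) such that each
  \( x \in X \) satisfies \( G[x] \subseteq [x]_{F_{i}} \) for all but at most \( \delta n \)
  indices \( i \).
\end{corollary}

\begin{proof}
  Keep the notation of Lemma \ref{lem:sampling}. Take a Borel map \( c \) from \( X \) to a finite
  set \( P \) which is injective on each \( (GH)[x] \). For every \( \beta \in \Sigma^{P} \), put on
  the list the relation \( \tau_{\beta \circ c}(x) = \tau_{\beta \circ c}(y) \). When \( \beta \) is
  uniformly distributed, so is the restriction of \( \beta \circ c \) to \( (GH)[x] \).
\end{proof}

\section{Overview of the proof}
\label{sec:overview}

Nothing in this section is used later. It explains how the pieces fit together and where the
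techniques come from.

\subsection{The big picture}

Suppose that for a very rapidly increasing sequence of scales we have one scattered set at each
scale. One can then build an increasing sequence of finite equivalence relations by letting each
component absorb the smaller classes near it. The sequence exhausts the orbit of any point that
belongs to infinitely many of the sets. A bounded number of scattered sets per scale is just as
good, by the pigeonhole principle. This much is familiar from \cite{CJMST}. The task is to ensure
that {\it every} point is covered infinitely often.

At a single scale we shall have a long list of attempts to cover \( X \) by four scattered sets.
The list comes with a \dfn{counter}: an increasing sequence of functions
\( v_{0} \le v_{1} \le \cdots \) which vary slowly along orbits, and such that \( v_{k} \) exceeds
\( v_{k-1} \) by one wherever the \( k \)th attempt fails. The essential point is that the counter
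is bounded by a constant which does not depend on the length of the list.

The attempt used at scale \( j \) is chosen by reading the counter of scale \( j + 1 \). Roughly, a
point \( x \) uses attempt number \( t_{j}(x) \), where
\[ t_{j}(x) = 1 + v^{j+1}_{t_{j+1}(x)}(x). \]
This recursion has no starting point, but it is monotone and so has a least solution, the limit of
the solutions of the truncated systems. If the chosen attempt failed at \( x \) at all large scales,
then the error caused by a truncation would be passed down undiminished from scale to scale, and the
truncated solutions could not converge.

\subsection{Bounded multiplicity}

The first step towards a counter is a list of attempts in which each point fails only a bounded
number of times. This is in the spirit of the orthogonal markers of \cite{GaoJackson}. An attempt is
encoded by a map from \( X \) to probability vectors with three atoms, and it fails where the map has
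large energy. In Section \ref{sec:energy} we construct arbitrarily many such maps whose total energy
at each point is bounded. Each map is obtained by minimizing a weighted energy, and the weights are
ground states of the stability inequality for the maps already built. This device is borrowed from
the minimal hypersurface method of R.~Schoen and S.-T.~Yau \cite{SchoenYau}. Competitors are produced
by a random projection, as in the work of H.~Federer and W.~Fleming \cite{FedererFleming} and of
R.~Hardt and F.-H.~Lin \cite{HardtLin}. We use three atoms because the singular set of the
projection then has codimension three, which makes its derivative square integrable.

\subsection{Slow variation}

The number of failures at a point is now bounded, but it need not vary slowly. For that, the number
of attempts which fail somewhere along a long path must be small compared with the length of the
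path. Adding one random scattered set to each attempt achieves this for a given path with
overwhelming probability. The Local Lemma of Section \ref{sec:local-lemma} achieves it for all paths
at once.

\section{A local lemma}
\label{sec:local-lemma}

Borel versions of the Local Lemma of P.~Erd\H{o}s and L.~Lov\'asz \cite{ErdosLovasz} were proved
under subexponential growth in \cite{CGMPT} and under finite asymptotic separation index in
\cite{BernshteynWeilacher}. We need one under uniform amenability. It rests on the polynomial of
J.~Shearer \cite{Shearer}; see also \cite{ScottSokal}. We fix the labels one at a time while
preserving positivity of such polynomials, in the manner of the interlacing method \cite{MSS}.

Let \( S \) be the vertex set of a finite graph, and let \( N[x] \) consist of \( x \) and its
neighbors. For \( q : S \to [0,\infty) \) and \( T \subseteq S \) put
\[ Z_{q}(T) = \sum_{\substack{I \subseteq T \\ I \textrm{ independent}}}\ \prod_{x \in I}
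\bigl(-q(x)\bigr). \]
We call \( q \) \dfn{admissible} if \( Z_{q}(T) > 0 \) for all \( T \subseteq S \). Taking
singletons for \( T \), we see that an admissible \( q \) is everywhere less than \( 1 \).

\begin{lemma}
  \label{lem:shearer}
  Admissible functions have the following properties.
  \begin{enumerate}[(i)]
  \item\label{item:small} If \( |N[x]| \le d \) and \( q(x) \le 1/(4d) \) for all \( x \), then
    \( q \) is admissible.
  \item\label{item:clique} Let \( q \) be admissible and let \( K \subseteq S \) be a clique. There
    are numbers \( r(x) > 0 \), \( x \in K \), such that every \( q' \ge 0 \) which agrees with
    \( q \) off \( K \) and satisfies \( \sum_{K} rq' \le \sum_{K} rq \) is admissible.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Write \( Z = Z_{q} \). For \( x \in T \) we have
  \begin{equation}
    \label{eq:recursion}
    Z(T) = Z(T - x) - q(x)\, Z(T \setminus N[x]).
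  \end{equation}

  \eqref{item:small} We show by induction on \( |T| \) that
  \( Z(T) \ge (1 - \frac{1}{2d})\, Z(T - x) > 0 \). Removing the neighbors of \( x \) one at a time
  gives \( Z(T \setminus N[x]) \le (1 - \frac{1}{2d})^{-d} Z(T - x) \le 2 Z(T - x) \), and
  \eqref{eq:recursion} completes the step.

  \eqref{item:clique} We first claim that
  \begin{equation}
    \label{eq:monotone}
    \frac{Z(T \setminus W)}{Z(T)} \le \frac{Z(T' \setminus W)}{Z(T')}
    \quad \textrm{for all } T \subseteq T' \subseteq S \textrm{ and } W \subseteq S.
  \end{equation}
  We argue by induction on \( |T'| \). By telescoping, it is enough to treat \( W = \{x\} \) with
  \( x \in T' \). If \( x \notin T \), the left side is \( 1 \), and the right side is at least
  \( 1 \) by \eqref{eq:recursion}. If \( x \in T \), then
  \[ \frac{Z(T)}{Z(T - x)} = 1 - q(x)\, \frac{Z\bigl((T - x) \setminus N[x]\bigr)}{Z(T - x)}, \]
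  the same holds for \( T' \), and the inductive hypothesis applies to
  \( T - x \subseteq T' - x \). This proves the claim.

  Set \( r(x) = Z(S \setminus N[x])/Z(S \setminus K) \). An independent set contains at most one
  point of \( K \), and \( K \subseteq N[x] \) for \( x \in K \). Together with
  \eqref{eq:monotone} this gives, for every \( T \subseteq S \),
  \[ \frac{Z_{q'}(T)}{Z(T \setminus K)} = 1 - \sum_{x \in K \cap T} q'(x)\,
  \frac{Z(T \setminus N[x])}{Z(T \setminus K)} \ge 1 - \sum_{K} rq' \ge 1 - \sum_{K} rq
  = \frac{Z(S)}{Z(S \setminus K)} > 0. \qedhere \]
\end{proof}

\begin{theorem}[Local Lemma]
  \label{thm:local-lemma}
  Let \( G \) be a controlled entourage with \( |G[x]| \le D \) for all \( x \), and let
  \( \Sigma \) be a non-empty finite set. Let \( \mathcal{B}_{x} \subseteq \Sigma^{G[x]} \),
  \( x \in X \), be a Borel family of events, each of uniform probability at most
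  \( 1/(8D^{2}) \). There is a Borel \( \omega : X \to \Sigma \) such that
  \( \omega|_{G[x]} \notin \mathcal{B}_{x} \) for all \( x \in X \).
\end{theorem}

Note that the hypothesis does not involve the size of \( \Sigma \).

\begin{proof}
  Declare distinct points \( x, y \) adjacent if \( G[x] \cap G[y] \ne \es \). Admissibility will
  refer to finite induced subgraphs of this graph. Its closed neighborhoods have at most
  \( D^{2} \) points, and each \( G[v] \) is a clique. Pick \( \delta > 0 \) with
  \( |\Sigma|^{\delta D} \le 2 \), and let \( F_{1}, \ldots, F_{n} \) be given by Corollary
  \ref{cor:partitions} for \( G \) and \( \delta \).

  We define \( \omega \) in finitely many rounds. At any moment, let \( c(x) \) be the conditional
  probability of \( \mathcal{B}_{x} \) given the labels assigned so far, and let \( j(x) \) be the
  number of labeled points in \( G[x] \). We maintain Borel functions
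  \( q_{1}, \ldots, q_{n} : X \to [0,\infty) \) such that \( q_{i} \) is admissible on every
  \( F_{i} \)-class and
  \begin{equation}
    \label{eq:lll-invariant}
    \bigl(2c(x)\bigr)^{n} \le |\Sigma|^{\delta n j(x)} \prod_{i=1}^{n} q_{i}(x)
    \quad \textrm{for all } x \in X.
  \end{equation}
  At the start \( q_{i} = 1/(4D^{2}) \) works, by Lemma \ref{lem:shearer}\eqref{item:small}. Once
  all points are labeled, \( c(x) \in \{0,1\} \), while the right side of
  \eqref{eq:lll-invariant} is less than \( 2^{n} \). Hence \( c(x) = 0 \), as required.

  Let us see how to label one point \( v \). Put \( K = G[v] \). Giving \( v \) the label \( s \)
  leaves \( c \) unchanged off \( K \), and multiplies \( c(x) \), \( x \in K \), by a factor
  \( \xi_{s}(x) \), which we take to be \( 1 \) if \( c(x) = 0 \). The average of \( \xi_{s}(x) \)
  over \( s \in \Sigma \) is \( 1 \), so \( 0 \le \xi_{s}(x) \le |\Sigma| \). Let \( I \) be the set
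  of those \( i \) for which \( K \subseteq [v]_{F_{i}} \). For \( i \in I \), let \( r_{i} \) be
  given by Lemma \ref{lem:shearer}\eqref{item:clique} for \( q_{i} \) on \( [v]_{F_{i}} \), and put
  \[ \ell_{i}(s) = \frac{\sum_{K} r_{i} q_{i} \xi_{s}}{\sum_{K} r_{i} q_{i}}, \]
  with \( \ell_{i}(s) = 1 \) if the denominator vanishes. Each of these functions has average
  \( 1 \). So there is an \( s \) with \( \sum_{i \in I} \ell_{i}(s) \le |I| \), and therefore
  \( \prod_{i \in I} \ell_{i}(s) \le 1 \). Give \( v \) the first such label \( s \). For
  \( i \notin I \) put \( \ell_{i}(s) = |\Sigma| \). Now define
  \[ q_{i}' = q_{i} \xi_{s}/\ell_{i}(s) \textrm{ on } K, \qquad q_{i}' = q_{i} \textrm{ off } K. \]
  If \( \ell_{i}(s) = 0 \), then \( q_{i}\xi_{s} \) vanishes on \( K \), and we set
  \( q_{i}' = 0 \) there.

  By Lemma \ref{lem:shearer}\eqref{item:clique}, \( q_{i}' \) is admissible on each
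  \( F_{i} \)-class. For \( i \in I \) this follows from the definition of \( \ell_{i} \). For
  \( i \notin I \) we have \( q_{i}' \le q_{i} \), and \( K \) meets each class in a clique.
  Moreover, for \( x \in K \),
  \[ \xi_{s}(x)^{n} \prod_{i} q_{i}(x) = \prod_{i} \ell_{i}(s) \prod_{i} q_{i}'(x)
  \le |\Sigma|^{\delta n} \prod_{i} q_{i}'(x). \]
  Since \( j(x) \) has increased by one, \eqref{eq:lll-invariant} is preserved.

  This step reads and changes \( q_{i} \) only on the \( F_{i} \)-classes that meet \( G[v] \).
  Take a finite Borel coloring of \( X \) in which distinct points related by
  \( \bigcup_{i} GF_{i}G \) get different colors. The steps for points of one color do not
  interfere, so we can label one color class in each round.
\end{proof}

\section{Fields of bounded total energy}
\label{sec:energy}

{\it In this section we fix a controlled entourage \( G \) and an integer \( D \) such that
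  \( |G[x]| \le D \) for all \( x \).} We write \( x \sim y \) if \( (x,y) \in G \) and
\( x \ne y \).

Let \( \Delta_{m} \) be the set of probability vectors on \( X \) with at most \( m \) atoms. A
\dfn{field} is a Borel map \( \lambda : X \to \Delta_{3} \) such that
\( \{(x,z) : z \in \supp \lambda(x)\} \) is controlled. Its \dfn{energy} at \( x \) is
\[ e_{\lambda}(x) = \sum_{y \sim x} \|\lambda(x) - \lambda(y)\|^{2}. \]
Note that \( e_{\lambda} \le 4D \). Our goal is Proposition \ref{prop:total-energy}, which produces
any number of fields with a uniform bound on the sum of their energies.

\subsection{Ground states}
\label{sec:ground-states}

A \dfn{tilt} is a Borel function \( a(x,y) > 0 \), defined for \( x \sim y \), such that
\( a(x,y)\,a(y,x) = 1 \). Its \dfn{budget} is the function
\[ h_{a}(x) = \sum_{y \sim x} \bigl(1 - a(x,y)\bigr). \]
Three properties are immediate, the last one by convexity of the exponential function.
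\begin{itemize}
\item \( h_{a} \le D \).
\item If \( h_{a}(x) \ge -1 \), then \( a(x,y) \le D \) for all \( y \sim x \).
\item If \( a, b \) are tilts and \( 0 \le \sigma \le 1 \), then \( a^{1-\sigma}b^{\sigma} \) is a
  tilt with budget at least \( (1-\sigma)h_{a} + \sigma h_{b} \).
\end{itemize}
Because of the first property, the total energy will stay bounded as long as it is dominated by a
budget. The next lemma says when a budget can be adjusted. For a finite \( Y \subseteq X \) and
functions \( w, \phi \) on \( Y \), let
\[ \Dir_{w}(\phi) = \sum_{x \in Y} w(x) \sum_{y \in Y,\ y \sim x}
\bigl(\phi(x) - \phi(y)\bigr)^{2}. \]

\begin{lemma}
  \label{lem:ground-state}
  Let \( a \) be a tilt with \( h_{a} \ge -1 \) and let \( Y \subseteq X \) be finite. There is
  \( w : Y \to (0,\infty) \) with the following property. If \( J : Y \to \mathbb{R} \) satisfies
  \[ \sum_{Y} w \phi^{2} J \le \frac{1}{2D}\, \Dir_{w}(\phi)
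  \quad \textrm{for all } \phi : Y \to [0,\infty), \]
  then there is a tilt \( a' \), which differs from \( a \) only on edges inside \( Y \), such that
  \( h_{a'} \ge h_{a} + J \) on \( Y \).
\end{lemma}

\begin{proof}
  We work in the graph induced on \( Y \). Let \( h^{Y}_{a} \) be the part of \( h_{a} \) that comes
  from its edges, and let \( \mathcal{E}(f) \) be the sum of \( (f(x) - f(y))^{2} \) over its
  unordered edges. For \( u : Y \to (0,\infty) \) write \( a_{u}(x,y) = u(y)/u(x) \). Expanding the
  squares gives
  \begin{equation}
    \label{eq:ground-state}
    \mathcal{E}(f) - \sum_{Y} h^{Y}_{a} f^{2}
    = \sum_{\{x,y\}} \Bigl( \sqrt{a(x,y)}\, f(x) - \sqrt{a(y,x)}\, f(y) \Bigr)^{2} \ge 0.
  \end{equation}
  There is a converse:
  \begin{equation}
    \label{eq:perron}
    \textrm{if } \sum_{Y} W f^{2} \le \mathcal{E}(f) \textrm{ for all } f \ge 0, \textrm{ then }
    W \le h^{Y}_{a_{u}} \textrm{ for some } u > 0.
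  \end{equation}
  Indeed, by the Perron--Frobenius Theorem, on each component of \( Y \) the lowest eigenvalue of
  the form \( \mathcal{E}(f) - \sum W f^{2} \) has a positive eigenvector \( u \). Testing on
  \( u \) shows that this eigenvalue is non-negative, and the eigenvalue equation says that it is
  equal to \( h^{Y}_{a_{u}}(x) - W(x) \) at each point \( x \) of the component.

  Apply \eqref{eq:perron} to \( W = h^{Y}_{a} \) and put \( w = u^{2} \). Replacing \( a \) by
  \( a_{u} \) inside \( Y \) does not decrease the budget, so \( u(y) \le D u(x) \) for adjacent
  \( x, y \in Y \). Hence \( w(x) + w(y) \le 2D\, u(x)u(y) \). If \( J \) is as in the statement and
  \( f = u\phi \), then by \eqref{eq:ground-state} for \( a_{u} \),
  \[ \sum_{Y} J f^{2} \le \sum_{\{x,y\}} u(x)u(y) \bigl(\phi(x) - \phi(y)\bigr)^{2}
  = \mathcal{E}(f) - \sum_{Y} h^{Y}_{a_{u}} f^{2}. \]
  A second application of \eqref{eq:perron}, to \( W = h^{Y}_{a_{u}} + J \), gives the values of
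  \( a' \) inside \( Y \).
\end{proof}

\subsection{Removing an atom}
\label{sec:projection}

\begin{lemma}
  \label{lem:projection}
  There is an absolute constant \( C_{0} \ge 1 \) with the following property. For every finite
  \( T \subseteq X \) there are jointly distributed random vectors \( \pi(\alpha) \in \Delta_{3} \),
  indexed by the \( \alpha \in \Delta_{4} \) supported in \( T \), such that
  \( \supp \pi(\alpha) \subseteq \supp \alpha \), \( \pi(\alpha) = \alpha \) for
  \( \alpha \in \Delta_{3} \), and
  \[ \Ex\, \|\pi(\alpha) - \pi(\beta)\|^{2} \le C_{0} \|\alpha - \beta\|^{2}. \]
\end{lemma}

\begin{proof}
  Let \( \xi_{z} \), \( z \in T \), be independent and uniformly distributed in \( [1,2] \). Let
  \( m(\alpha) \) be the fourth largest of the numbers \( \xi_{z}\alpha(z) \), which is understood
  to be \( 0 \) for \( \alpha \in \Delta_{3} \). Put
  \[ \tilde{\alpha}(z) = \max\bigl\{ \alpha(z) - m(\alpha)/\xi_{z},\ 0 \bigr\}, \qquad
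  \pi(\alpha) = \tilde{\alpha}/\|\tilde{\alpha}\|. \]
  The vector \( \tilde{\alpha} \) has at most three atoms, and it equals \( \alpha \) for
  \( \alpha \in \Delta_{3} \).

  Suppose \( \|\tilde{\alpha}\| \le s \le 1/16 \). Then \( \alpha \) has four atoms, and the four
  numbers \( \xi_{z}\alpha(z) \) are within \( 2s \) of the largest one, which is at least
  \( 1/4 \). So every atom has mass at least \( 1/16 \). Once the position and the value of the
  largest number are fixed, each of the other three \( \xi_{z} \) is confined to an interval of
  length \( 32 s \). Thus
  \[ \mathbb{P}\bigl( \|\tilde{\alpha}\| \le s \bigr) \le 4 (32 s)^{3}. \]
  It follows that \( \pi(\alpha) \) is almost surely defined and that
  \( \Ex\, \|\tilde{\alpha}\|^{-2} \) is bounded by an absolute constant.

  Since \( |m(\alpha) - m(\beta)| \le 2\|\alpha - \beta\| \) and at most eight coordinates are
  involved, \( \|\tilde{\alpha} - \tilde{\beta}\| \le 17 \|\alpha - \beta\| \). It remains to use
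  \( \|\pi(\alpha) - \pi(\beta)\| \le 2\|\tilde{\alpha} - \tilde{\beta}\|/\|\tilde{\alpha}\| \).
\end{proof}

\subsection{Improving a field on a finite set}
\label{sec:improving}

For a finite \( Y \subseteq X \) let
\[ Y^{\circ} = \{x \in Y : G[x] \subseteq Y\} \quad \textrm{and} \quad
\partial Y = \{x \in Y : G^{2}[x] \not\subseteq Y\}. \]
Making a field constant on \( Y^{\circ} \) removes all of its energy from
\( Y \setminus \partial Y \), at a cost on \( \partial Y \). We would like to perform only a small
fraction \( \sigma \) of this move, but a convex combination of the two fields has four atoms. The
next lemma finds a field with three atoms which does as well, up to an error of the kind that Lemma
\ref{lem:ground-state} can absorb.

\begin{lemma}[Improvement Step]
  \label{lem:improvement}
  There is a constant \( C_{2} \), depending only on \( D \), with the following property. Let
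  \( \lambda \) be a field, let \( Y \subseteq X \) be finite, and let \( z \in Y \),
  \( w : Y \to (0,\infty) \), and \( 0 \le \sigma \le 1/4 \). There is a field \( \lambda^{*} \),
  equal to \( \lambda \) off \( Y^{\circ} \), such that
  \( \supp \lambda^{*}(x) \subseteq \supp \lambda(x) \cup \{z\} \) for all \( x \), and
  \[ \sum_{Y} w \phi^{2} \Bigl( e_{\lambda^{*}} - (1-\sigma) e_{\lambda}
  - 48 D \sigma \chi_{\partial Y} \Bigr) \le C_{2}\, \Dir_{w}(\phi)
  \quad \textrm{for all } \phi : Y \to [0,\infty). \]
\end{lemma}

\begin{proof}
  Call a field \( \nu \) a \dfn{competitor} if \( \nu = \lambda \) off \( Y^{\circ} \) and
  \( \supp \nu(x) \subseteq \supp \lambda(x) \cup \{z\} \) for all \( x \). Competitors form a
  compact subset of a Euclidean space. Let \( S(\nu) \) be the set of \( x \in Y \) such that
  \( \nu \) differs from \( \lambda \) somewhere on \( G[x] \), and define the \dfn{cost} of
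  \( \nu \) at \( x \in Y \) by
  \[ c_{\nu}(x) =
  \begin{cases}
    2e_{\nu}(x) + \frac{1}{2} e_{\lambda}(x) & \textrm{if } x \in S(\nu),\\
    e_{\lambda}(x) & \textrm{otherwise.}
  \end{cases} \]
  Off \( S(\nu) \) we have \( e_{\nu} = e_{\lambda} \). Therefore
  \begin{equation}
    \label{eq:cost-bounds}
    e_{\nu} \le c_{\nu} \le 2e_{\nu} + \tfrac{1}{2} e_{\lambda} \quad \textrm{on } Y.
  \end{equation}
  The function \( \nu \mapsto c_{\nu}(x) \) is continuous on the open set where
  \( x \in S(\nu) \), and off that set it agrees with its continuous lower bound
  \( e_{\nu}(x) \). So it is lower semicontinuous, and we may let \( \lambda^{*} \) be a competitor
  which minimizes \( \sum_{Y} w c_{\nu} \).

  {\bf Step 1:} Interpolation along a level set. Fix a competitor \( \nu \) and a function
  \( \phi : Y \to [0,\infty) \). Put \( C_{1} = 24 C_{0} \) and \( \epsilon = 1/(24 C_{1}) \). For
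  \( t > 0 \), let \( \psi_{t} : [0,\infty) \to [0,1] \) be equal to \( 0 \) on \( [0,t] \), equal
  to \( 1 \) on \( [(1+\epsilon)t, \infty) \), and affine in between. Put
  \( \theta_{t} = \psi_{t} \circ \phi \) and
  \[ \alpha_{t}(x) = \bigl(1 - \theta_{t}(x)\bigr) \lambda^{*}(x) + \theta_{t}(x)\, \nu(x),
  \qquad x \in Y. \]
  This vector is supported in \( \supp \lambda(x) \cup \{z\} \), so it belongs to \( \Delta_{4} \).
  With \( \pi \) from Lemma \ref{lem:projection}, let \( \nu_{t} = \pi \circ \alpha_{t} \) on
  \( Y \) and \( \nu_{t} = \lambda \) elsewhere. This is a random competitor. For adjacent
  \( x, y \in Y \),
  \[ \|\alpha_{t}(x) - \alpha_{t}(y)\| \le \|\lambda^{*}(x) - \lambda^{*}(y)\|
  + \|\nu(x) - \nu(y)\| + 2 |\theta_{t}(x) - \theta_{t}(y)|. \]
  An edge leaving \( Y \) has no endpoint in \( Y^{\circ} \), so it contributes equally to the
  energies of all competitors. Writing
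  \( |\nabla f|^{2}(x) = \sum_{y \in Y,\, y \sim x} (f(x) - f(y))^{2} \), we obtain
  \begin{equation}
    \label{eq:expected-energy}
    \Ex\, e_{\nu_{t}} \le 3 C_{0} \bigl( e_{\lambda^{*}} + e_{\nu}
    + 4 |\nabla \theta_{t}|^{2} \bigr) \quad \textrm{on } Y.
  \end{equation}

  Let \( \phi_{-}(x) \) and \( \phi_{+}(x) \) be the minimum and the maximum of \( \phi \) on
  \( G[x] \cap Y \), and put
  \[ M_{t} = \bigl\{ x \in Y : \phi_{-}(x)/(1+\epsilon) < t < \phi_{+}(x) \bigr\}, \qquad
  s = (e_{\lambda} + e_{\lambda^{*}} + e_{\nu})\, \chi_{S(\lambda^{*}) \cup S(\nu)}. \]
  We claim that at every \( x \in Y \)
  \begin{equation}
    \label{eq:pointwise}
    \Ex\, c_{\nu_{t}} - c_{\lambda^{*}} \le (c_{\nu} - c_{\lambda^{*}})\, \chi_{\{\phi > t\}}
    + C_{1} s \chi_{M_{t}} + C_{1} |\nabla \theta_{t}|^{2}.
  \end{equation}
  There are four cases.
  \begin{itemize}
  \item If \( t \ge \phi_{+}(x) \), then \( \nu_{t} = \lambda^{*} \) on \( G[x] \) and
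    \( \phi(x) \le t \).
  \item If \( (1+\epsilon)t \le \phi_{-}(x) \), then \( \nu_{t} = \nu \) on \( G[x] \) and
    \( \phi(x) > t \).
  \item If \( x \notin S(\lambda^{*}) \cup S(\nu) \), then \( \nu_{t} \), \( \lambda^{*} \), and
    \( \nu \) all agree with \( \lambda \) on \( G[x] \).
  \item Otherwise \( x \in M_{t} \) and
    \( s(x) = e_{\lambda}(x) + e_{\lambda^{*}}(x) + e_{\nu}(x) \).
  \end{itemize}
  In the first three cases the left side of \eqref{eq:pointwise} equals the first term on the right.
  In the last case \eqref{eq:cost-bounds} and \eqref{eq:expected-energy} give
  \( \Ex\, c_{\nu_{t}} \le C_{1}(s + |\nabla \theta_{t}|^{2}) \), which suffices because costs are
  non-negative.

  {\bf Step 2:} Averaging over levels. By minimality of \( \lambda^{*} \), the sum of the right side
  of \eqref{eq:pointwise} against \( w \) is non-negative for every \( t \). We integrate it with
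  respect to \( 2t\, dt \). The integral of \( \chi_{\{\phi > t\}} \) is \( \phi^{2} \). Since
  \( \phi_{+} \le \phi + |\nabla\phi| \) and
  \( \phi^{2} - 2\phi|\nabla\phi| \le \phi_{-}^{2} \le \phi^{2} \), we have
  \[ \int_{0}^{\infty} \chi_{M_{t}}\, 2t\, dt = \phi_{+}^{2} - \frac{\phi_{-}^{2}}{(1+\epsilon)^{2}}
  \le 4\phi |\nabla\phi| + |\nabla\phi|^{2} + 2\epsilon\phi^{2}
  \le 3\epsilon\phi^{2} + \frac{5}{\epsilon} |\nabla\phi|^{2}. \]
  For each \( r > 0 \),
  \[ \int_{0}^{\infty} \psi_{t}'(r)^{2}\, 2t\, dt = \int_{r/(1+\epsilon)}^{r}
  \frac{2t\, dt}{\epsilon^{2}t^{2}} \le \frac{2}{\epsilon}, \]
  so Minkowski's inequality yields
  \( \int_{0}^{\infty} |\nabla\theta_{t}|^{2}\, 2t\, dt \le \frac{2}{\epsilon} |\nabla\phi|^{2} \).
  As \( s \le 12 D \) and \( 3\epsilon C_{1} = 1/8 \), we conclude that
  \begin{equation}
    \label{eq:stability}
    \sum_{Y} w\phi^{2} \bigl( c_{\lambda^{*}} - c_{\nu} - \tfrac{1}{8} s \bigr)
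    \le C'\, \Dir_{w}(\phi), \quad \textrm{where } C' = 62 D C_{1}/\epsilon.
  \end{equation}

  {\bf Step 3:} Two competitors. First take \( \nu = \lambda \). Off \( S(\lambda^{*}) \) the
  bracket in \eqref{eq:stability} vanishes, and on \( S(\lambda^{*}) \) it equals
  \( \frac{15}{8} e_{\lambda^{*}} - \frac{3}{4} e_{\lambda} \). In both cases it is at least
  \( e_{\lambda^{*}} - e_{\lambda} \), so
  \begin{equation}
    \label{eq:first}
    \sum_{Y} w\phi^{2} ( e_{\lambda^{*}} - e_{\lambda} ) \le C'\, \Dir_{w}(\phi).
  \end{equation}
  Next let \( \nu \) be the competitor which equals the point mass at \( z \) everywhere on
  \( Y^{\circ} \). Then \( e_{\nu} \le 4D\chi_{\partial Y} \) on \( Y \). By
  \eqref{eq:cost-bounds}, the bracket is at least
  \[ \tfrac{7}{8} e_{\lambda^{*}} - \tfrac{5}{8} e_{\lambda} - \tfrac{17}{8} e_{\nu}
  \ge \tfrac{7}{8} \bigl( e_{\lambda^{*}} - \tfrac{3}{4} e_{\lambda} - 3 e_{\nu} \bigr), \]
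  and therefore
  \begin{equation}
    \label{eq:second}
    \sum_{Y} w\phi^{2} \bigl( e_{\lambda^{*}} - \tfrac{3}{4} e_{\lambda}
    - 12 D \chi_{\partial Y} \bigr) \le 2C'\, \Dir_{w}(\phi).
  \end{equation}
  Adding \eqref{eq:first} and \eqref{eq:second} with weights \( 1 - 4\sigma \) and \( 4\sigma \)
  proves the lemma with \( C_{2} = 2C' \).
\end{proof}

\subsection{Many fields on one budget}
\label{sec:many-fields}

\begin{proposition}
  \label{prop:total-energy}
  There is a constant \( C_{3} \), depending only on \( D \), such that for every \( N \) there are
  fields \( \lambda_{1}, \ldots, \lambda_{N} \) with
  \( \sum_{k=1}^{N} e_{\lambda_{k}}(x) \le C_{3} \) for all \( x \in X \).
\end{proposition}

\begin{proof}
  Let \( \kappa = \min\{1/(2DC_{2}),\, 1/(96D)\} \). By induction on \( k \le N \) we construct
  fields \( \lambda_{1}, \ldots, \lambda_{k} \) and a tilt \( b \) such that
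  \begin{equation}
    \label{eq:outer}
    \kappa V \le \frac{k}{2N} + h_{b}, \quad \textrm{where }
    V = e_{\lambda_{1}} + \cdots + e_{\lambda_{k}}.
  \end{equation}
  Since \( h_{b} \le D \), the case \( k = N \) gives the proposition with
  \( C_{3} = (D+1)/\kappa \). For \( k = 0 \) take \( b = 1 \).

  Suppose \eqref{eq:outer} holds for some \( k < N \). A \dfn{state} is a triple
  \( (\lambda, a, \mu) \), consisting of a field, a tilt, and a Borel function
  \( \mu : X \to [0, 1/2] \), such that
  \begin{equation}
    \label{eq:inner}
    \kappa (V + e_{\lambda}) \le \frac{k}{2N} + \mu + h_{a}.
  \end{equation}
  We get a state by letting \( \lambda(x) \) be the point mass at \( x \), \( a = b \), and
  \( \mu = 1/2 \). To complete the induction we need a state with \( \mu \le 1/(2N) \).

  \medskip

  \textbf{Claim.} Let \( (\lambda, a, \mu) \) be a state, let \( F \) be a controlled Borel
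  equivalence relation, and let \( 0 \le \sigma \le 1/4 \). Put
  \( \partial F = \{x : G^{2}[x] \not\subseteq [x]_{F}\} \). There is a state
  \( (\lambda', a', \mu') \) with
  \( \mu' = (1-\sigma)\mu + \frac{\sigma}{2} \chi_{\partial F} \).

  \textit{Proof of claim.} Let \( \bar{a} = a^{1-\sigma}b^{\sigma} \). A convex combination of
  \eqref{eq:inner} and \eqref{eq:outer} gives
  \begin{equation}
    \label{eq:combination}
    \kappa \bigl( V + (1-\sigma) e_{\lambda} \bigr) \le \frac{k}{2N} + (1-\sigma)\mu + h_{\bar{a}}.
  \end{equation}
  In particular, \( h_{\bar{a}} \ge -1 \). Let \( Y \) be an \( F \)-class. Take \( w \) from Lemma
  \ref{lem:ground-state} for \( \bar{a} \) and \( Y \), and then \( \lambda^{*} \) from Lemma
  \ref{lem:improvement} with \( z = \min Y \). By the choice of \( \kappa \), the function
  \[ J = \kappa e_{\lambda^{*}} - \kappa(1-\sigma) e_{\lambda}
  - \frac{\sigma}{2} \chi_{\partial Y} \]
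  satisfies the hypothesis of Lemma \ref{lem:ground-state}. So \( \bar{a} \) can be changed inside
  \( Y \) to a tilt with budget at least \( h_{\bar{a}} + J \) on \( Y \). Adding \( J \) to both
  sides of \eqref{eq:combination}, we see that this tilt, \( \lambda^{*} \), and \( \mu' \) satisfy
  \eqref{eq:inner} on \( Y \).

  Changing the field on \( Y^{\circ} \) and the tilt inside \( Y \) affects neither the energy nor
  the budget outside \( Y \). We may therefore make these changes on all classes simultaneously.
  They can be chosen in a Borel way. Indeed, enumerate \( Y \) and the supports of
  \( \lambda(x) \), \( x \in Y \), in increasing order. The pairs formed by a competitor and a tilt
  inside \( Y \) which satisfy \eqref{eq:inner} with \( \mu' \) on \( Y \) then make up a non-empty
  subset of a Euclidean space. This subset is compact, because \eqref{eq:inner} confines the values
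  of the tilt to \( [1/D, D] \), and membership in it is a Borel condition on \( Y \) and the pair.
  Borel sets with compact sections admit Borel uniformizations \cite[18.18]{Kechris}. Finally,
  \( \supp \lambda'(x) \subseteq \supp \lambda(x) \cup [x]_{F} \), so \( \lambda' \) is a field.
  \hfill\( \square_{\textrm{claim}} \)

  \medskip

  Let \( \delta = 1/(4N) \), and let \( F_{1}, \ldots, F_{n} \) be given by Corollary
  \ref{cor:partitions} for \( G^{2} \) and \( \delta \). Repeating the list, we may assume that
  \( n \ge 4 \). Apply the claim to \( F_{1}, \ldots, F_{n} \) in turn, with \( \sigma = 1/n \).
  Each point lies in at most \( \delta n \) of the sets \( \partial F_{i} \), so \( \mu \) is
  replaced by a function not exceeding
  \[ (1 - 1/n)^{n} \mu + \delta/2 \le \mu/2 + \delta/2. \]
  After finitely many such cycles we reach a state with \( \mu \le 2\delta = 1/(2N) \).
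\end{proof}

\begin{corollary}
  \label{cor:multiplicity}
  There is \( M \ge 1 \), depending only on \( D \), such that for every \( N \) there are Borel
  sets \( Z_{1}, \ldots, Z_{N} \subseteq X \) with the following properties: each point belongs to
  at most \( M \) of them, and each \( X \setminus Z_{k} \) is a union of three \( G \)-scattered
  sets.
\end{corollary}

\begin{proof}
  Let \( Z_{k} = \{x : e_{\lambda_{k}}(x) \ge 1/36\} \) and \( M = 36 C_{3} \). Fix \( k \), and let
  \( m_{1}(x) \ge m_{2}(x) \ge m_{3}(x) \ge m_{4}(x) = 0 \) be the largest coordinates of
  \( \lambda_{k}(x) \). Since \( \sum_{i=1}^{3} i\,(m_{i} - m_{i+1}) = 1 \), the sets
  \[ A_{i} = \bigl\{ x \notin Z_{k} : m_{i}(x) - m_{i+1}(x) \ge 1/6 \bigr\}, \qquad i = 1,2,3, \]
  cover \( X \setminus Z_{k} \). If \( x, y \in A_{i} \) are adjacent, then
  \( \|\lambda_{k}(x) - \lambda_{k}(y)\| < 1/6 \), so the two vectors have the same set of \( i \)
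  heaviest atoms. Thus the vectors \( \lambda_{k}(x) \) have a common atom as \( x \) ranges over a
  \( G \)-component of \( A_{i} \). The support of a field is controlled, and so \( A_{i} \) is
  \( G \)-scattered.
\end{proof}

\section{Counters}
\label{sec:counters}

\begin{proposition}
  \label{prop:counters}
  For every controlled entourage \( G \) and every \( \epsilon > 0 \) there is a constant
  \( C = C(G,\epsilon) \) such that for every \( N \) there are Borel functions
  \( v_{0}, \ldots, v_{N} : X \to [0,C] \) with the following properties.
  \begin{enumerate}[(i)]
  \item\label{item:increments} \( v_{0} = 0 \), and \( 0 \le v_{k} - v_{k-1} \le 1 \) for
    \( 1 \le k \le N \).
  \item\label{item:slow} \( |v_{k}(x) - v_{k}(y)| \le \epsilon \) for all \( k \) and all
    \( (x,y) \in G \).
  \item\label{item:cover} For \( 1 \le k \le N \), the set \( \{x : v_{k}(x) - v_{k-1}(x) < 1\} \)
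    is a union of four \( G \)-scattered sets.
  \end{enumerate}
\end{proposition}

The sizes of the components in \eqref{item:cover} may depend on \( N \). What matters is that
\( C \) does not.

\begin{proof}
  Let \( D \) bound the sizes of the sets \( G[x] \), and let \( M \) be given by Corollary
  \ref{cor:multiplicity}. Put
  \[ b = (2eD^{3})^{1/\epsilon} \quad \textrm{and} \quad \delta = \frac{1}{bM}. \]
  Take \( \Sigma \) and \( H \) from Lemma \ref{lem:sampling} for \( G \) and \( \delta \). Let
  \( D_{H} \) bound the sizes of the sets \( H[x] \), pick \( n \) with \( 2^{n} \ge 8 D_{H}^{4} \),
  and put \( C = \epsilon n \). Only now do we fix \( N \) and take \( Z_{1}, \ldots, Z_{N} \) from
  Corollary \ref{cor:multiplicity}.

  {\bf Step 1:} Thinning. For a labeling \( \omega = (\omega_{1}, \ldots, \omega_{N}) \) with values
  in \( \Sigma^{N} \), let
  \[ Z_{k}' = \{ x \in Z_{k} : x \textrm{ is not safe for } \omega_{k} \}. \]
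  A \dfn{walk} is a finite sequence of points in which consecutive terms are \( G \)-related;
  repetitions are allowed. We shall find a Borel \( \omega \) such that
  \begin{equation}
    \label{eq:thin}
    \textrm{every walk with \( n \) terms meets \( Z_{k}' \) for at most \( \epsilon n \) indices
      \( k \).}
  \end{equation}

  Fix a walk with \( n \) terms, label the points near it independently and uniformly, and let
  \( Q \) be the number of indices \( k \) for which the walk meets \( Z_{k}' \). The corresponding
  \( N \) events are independent. Each term of the walk lies in at most \( M \) of the sets
  \( Z_{k} \), so the probabilities of these events add up to at most \( \delta M n \). Hence
  \( \Ex\, b^{Q} \le \exp(b \delta M n) = e^{n} \), and
  \[ \mathbb{P}(Q > \epsilon n) \le e^{n} b^{-\epsilon n} = (2D^{3})^{-n}. \]
  Let \( \mathcal{B}_{x} \) be the event that \eqref{eq:thin} fails for some walk starting at
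  \( x \). There are at most \( D^{n} \) such walks, so \( \mathcal{B}_{x} \) has probability at
  most \( (2D^{2})^{-n} \). It depends only on the labels in \( G'[x] \), where \( G' = HG^{n}H \)
  is a controlled entourage with \( |G'[x]| \le D' = D_{H}^{2} D^{n} \). Since
  \[ (2D^{2})^{-n} (D')^{2} = 2^{-n} D_{H}^{4} \le 1/8, \]
  Theorem \ref{thm:local-lemma} provides a Borel \( \omega \) satisfying \eqref{eq:thin}. Fix it.
  The set \( X \setminus Z_{k}' \) is the union of \( X \setminus Z_{k} \) and of the set of points
  safe for \( \omega_{k} \), so it is a union of four \( G \)-scattered sets.

  {\bf Step 2:} Counting. Let \( d \) be the path metric of \( G \). Put \( v_{0} = 0 \) and
  \[ v_{k}(x) = \sup \bigl\{ v_{k-1}(y) + \chi_{Z_{k}'}(y) - \epsilon\, d(x,y) :
  d(x,y) < \infty \bigr\}. \]
  These functions are Borel and \( \epsilon \)-Lipschitz with respect to \( d \), which is
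  \eqref{item:slow}. The choice \( y = x \) and the Lipschitz property of \( v_{k-1} \) show that
  \[ v_{k-1} + \chi_{Z_{k}'} \le v_{k} \le v_{k-1} + 1. \]
  This gives \eqref{item:increments} and \eqref{item:cover}.

  It remains to bound \( v_{k} \). Unwinding the recursion, \( v_{k}(x) \) is the supremum of
  \[ \sum_{i=1}^{k} \chi_{Z_{i}'}(y_{i}) - \epsilon \ell, \quad \textrm{where }
  \ell = \sum_{i=1}^{k} d(y_{i}, y_{i+1}) < \infty \textrm{ and } y_{k+1} = x. \]
  The points \( y_{i} \) lie on a walk with \( \ell + 1 \) terms, which is covered by at most
  \( \ell/n + 1 \) walks with \( n \) terms. By \eqref{eq:thin} the first sum is at most
  \( \epsilon\ell + \epsilon n \). Thus \( v_{k} \le \epsilon n = C \).
\end{proof}

\section{Reaching every orbit}
\label{sec:every-orbit}

\begin{theorem}[Main Theorem]
  \label{thm:main}
  An equivalence relation with a uniformly amenable filtration is hyperfinite. In particular, so is
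  the orbit equivalence relation of any Borel action of a countable amenable group.
\end{theorem}

\begin{proof}
  The second statement follows from the first one and Proposition \ref{prop:examples}.

  {\bf Step 1:} Choosing the scales. We construct controlled entourages \( L_{j} \), \( R_{j} \),
  \( B_{j} \), integers \( N_{j} \), and functions \( v^{j}_{k} \), for \( j \ge 1 \). Let
  \( L_{0} \), \( B_{-1} \), and \( B_{0} \) be the diagonal of \( X \). The rules are as follows.
  \begin{itemize}
  \item \( L_{j} = L_{j-1} \cup G_{j}B_{j-2}G_{j} \).
  \item \( N_{j} = 1 + \lceil C(L_{j+1}, 2^{-j-1}) \rceil \).
  \item The functions \( v^{j}_{0}, \ldots, v^{j}_{N_{j}} \) are given by Proposition
    \ref{prop:counters} for \( L_{j} \), \( 2^{-j} \), and \( N_{j} \). For
    \( 1 \le k \le N_{j} \), let \( W^{j}_{k,1}, \ldots, W^{j}_{k,4} \) be \( L_{j} \)-scattered
    sets with union \( \{v^{j}_{k} - v^{j}_{k-1} < 1\} \).
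  \item \( R_{j} \) is a controlled entourage which contains \( P \times P \) for every
    \( L_{j} \)-component \( P \) of each of the finitely many sets \( W^{j}_{k,i} \).
  \item \( B_{j} = B_{j-2}G_{j}R_{j}G_{j}B_{j-2} \).
  \end{itemize}
  This is not circular. The entourages \( L_{1} \) and \( L_{2} \) are determined at the outset.
  Once \( L_{j} \) and \( L_{j+1} \) are known, we obtain \( N_{j} \), \( v^{j}_{k} \),
  \( R_{j} \), and \( B_{j} \) in this order, and then \( L_{j+2} \).

  {\bf Step 2:} The least solution. For real \( t \in [0, N_{j}] \), define \( v^{j}(t,x) \) by
  linear interpolation between the values \( v^{j}(k,x) = v^{j}_{k}(x) \). This function is
  non-decreasing and \( 1 \)-Lipschitz in \( t \). For fixed \( t \) it changes by at most
  \( 2^{-j} \) along the edges of \( L_{j} \). For \( m \ge 1 \) define Borel functions
  \( t_{j}^{m} \) by downward induction on \( j \):
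  \[ t_{j}^{m}(x) = 0 \quad \textrm{for } j \ge m, \qquad
  t_{j}^{m}(x) = 1 + v^{j+1}\bigl(t_{j+1}^{m}(x), x\bigr) \quad \textrm{for } 1 \le j < m. \]
  By the choice of \( N_{j} \) we have \( 0 \le t_{j}^{m} \le N_{j} \), so the definition makes
  sense. Downward induction also shows that \( t_{j}^{m} \le t_{j}^{m+1} \). Hence the limits
  \( t_{j} = \lim_{m} t_{j}^{m} \) exist, are Borel, take values in \( [1, N_{j}] \), and satisfy
  \[ t_{j}(x) = 1 + v^{j+1}\bigl(t_{j+1}(x), x\bigr). \]
  Let \( (x,y) \in L_{j} \). For \( j \le i < m \) we have \( (x,y) \in L_{i+1} \), and so
  \[ |t_{i}^{m}(x) - t_{i}^{m}(y)| \le 2^{-i-1} + |t_{i+1}^{m}(x) - t_{i+1}^{m}(y)|. \]
  Summing over \( i \) and letting \( m \to \infty \), we get
  \begin{equation}
    \label{eq:slow-selection}
    |t_{j}(x) - t_{j}(y)| \le 2^{-j} \quad \textrm{for all } (x,y) \in L_{j}.
  \end{equation}

  {\bf Step 3:} Every point is covered infinitely often. Put
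  \[ U_{j} = \bigl\{ x \in X : v^{j}\bigl(t_{j}(x), x\bigr)
  - v^{j}\bigl(t_{j}(x) - 1, x\bigr) < 1 \bigr\}. \]
  We claim that each \( x \in X \) belongs to infinitely many \( U_{j} \). Suppose that
  \( x \notin U_{j} \) for all \( j > j_{0} \), where \( j_{0} \ge 1 \), and let \( m > j_{0} \). We
  show by downward induction that
  \[ t_{j}^{m}(x) \le t_{j}(x) - 1 \quad \textrm{for } j_{0} \le j \le m. \]
  For \( j = m \) this holds because \( t_{m}^{m} = 0 \) and \( t_{m} \ge 1 \). If it holds for some
  \( j > j_{0} \), then
  \[ t_{j-1}(x) - t_{j-1}^{m}(x) = v^{j}\bigl(t_{j}(x), x\bigr) - v^{j}\bigl(t_{j}^{m}(x), x\bigr)
  \ge v^{j}\bigl(t_{j}(x), x\bigr) - v^{j}\bigl(t_{j}(x) - 1, x\bigr) \ge 1. \]
  So \( t_{j_{0}}^{m}(x) \le t_{j_{0}}(x) - 1 \) for all \( m > j_{0} \). This contradicts
  \( t_{j_{0}}^{m}(x) \to t_{j_{0}}(x) \), and the claim is proved.

  {\bf Step 4:} Twelve sets per scale. If \( x \in U_{j} \), then \( v^{j}(\cdot, x) \) has slope
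  less than one on some interval \( (k-1, k) \) which meets \( (t_{j}(x) - 1, t_{j}(x)) \). For this
  \( k \) we have \( |t_{j}(x) - k| < 1 \), and \( x \in W^{j}_{k,i} \) for some \( i \). Therefore
  \( U_{j} \) is covered by the twelve Borel sets
  \[ U_{j}^{r,i} = \bigcup_{\substack{1 \le k \le N_{j} \\ k \equiv r \ (\mathrm{mod}\ 3)}}
  \bigl\{ x \in W^{j}_{k,i} : |t_{j}(x) - k| < 1 \bigr\},
  \qquad r \in \{0,1,2\},\ i \in \{1,2,3,4\}. \]
  On different terms of this union the values of \( t_{j} \) differ by more than one. By
  \eqref{eq:slow-selection}, no edge of \( L_{j} \) joins two different terms. So each
  \( L_{j} \)-component \( P \) of \( U_{j}^{r,i} \) lies in a component of a single
  \( W^{j}_{k,i} \), and \( P \times P \subseteq R_{j} \).

  {\bf Step 5:} Absorption. Fix \( r \), \( i \), and a parity of \( j \). For \( j \) of this
  parity we define Borel equivalence relations \( F_{j} \subseteq B_{j} \), starting from the
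  equality relation \( F_{-1} \) or \( F_{0} \). Let \( F_{j} \) be generated by \( F_{j-2} \) and
  the sets \( G_{j}[P] \times G_{j}[P] \), where \( P \) ranges over the \( L_{j} \)-components of
  \( U_{j}^{r,i} \). If an \( F_{j-2} \)-class meets both \( G_{j}[P] \) and \( G_{j}[P'] \), then a
  point of \( P \) is related to a point of \( P' \) by \( G_{j}B_{j-2}G_{j} \subseteq L_{j} \), and
  so \( P = P' \). Thus an \( F_{j} \)-class is either an \( F_{j-2} \)-class or the union of the
  \( F_{j-2} \)-classes which meet a single \( G_{j}[P] \). It follows that
  \( F_{j} \subseteq B_{j} \). In particular, \( F_{j} \) is a subrelation of \( E \) with finite
  classes.

  The increasing union \( F = \bigcup_{j} F_{j} \) is hyperfinite. If \( x \in U_{j}^{r,i} \), then
  \( G_{j}[x] \subseteq [x]_{F_{j}} \). So \( [x]_{F} = [x]_{E} \) whenever
  \( x \in U_{j}^{r,i} \) for infinitely many \( j \) of the chosen parity.

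  Varying \( r \), \( i \), and the parity, we get \( 24 \) hyperfinite relations
  \( F \subseteq E \). For each of them the set \( \{x : [x]_{F} = [x]_{E}\} \) is Borel and
  \( E \)-invariant, and \( E \) is hyperfinite on it. By Steps 3 and 4 these sets cover \( X \).
  Hence \( E \) is hyperfinite.
\end{proof}

\section{Lebesgue orbit equivalence}
\label{sec:loe}

We finish with the application to actions of locally compact groups.

\subsection{Cross sections}
\label{sec:cross-sections}

Let a locally compact group \( \Gamma \) act in a Borel way on a standard Borel space \( \Omega \).
The action embeds into a continuous action on a compact metrizable space \cite{Varadarajan}, so the
relation \( y \in Kx \) is Borel for every compact \( K \subseteq \Gamma \). Given a neighborhood
\( U \) of the identity, a set \( \mathcal{C} \subseteq \Omega \) is \dfn{\( U \)-lacunary} if
\( Ux \cap \mathcal{C} = \{x\} \) for all \( x \in \mathcal{C} \). In this case, for each compact
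\( K \), the sets \( K\omega \cap \mathcal{C} \), \( \omega \in \Omega \), have bounded size: cover
\( K \) by finitely many sets \( Vg \) with \( VV^{-1} \subseteq U \). A \dfn{cross section} is a
lacunary Borel set which meets every orbit. It is \dfn{cocompact} if \( K\mathcal{C} = \Omega \)
for some compact \( K \).

\begin{theorem}
  \label{thm:lcsc}
  Every Borel action of an amenable locally compact group has a cocompact cross section on which
  the orbit equivalence relation is hyperfinite. In particular, the orbit equivalence relation is
  Borel reducible to a hyperfinite one.
\end{theorem}

\begin{proof}
  The existence of cocompact cross sections is known (see \cite{SlutskyLOE}), and we recall the
  argument. By a theorem of Kechris \cite{KechrisSections}, there is a \( U \)-lacunary cross
  section \( \mathcal{C}' \) for some compact symmetric neighborhood \( U \) of the identity. Let
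  \( (g_{n})_{n \ge 1} \) be dense in \( \Gamma \). Each \( g_{n}\mathcal{C}' \) is lacunary, so the
  relation \( y \in Ux \) has bounded degree on it. Starting from \( \mathcal{C}_{0} = \es \), obtain
  \( \mathcal{C}_{n} \) by adding to \( \mathcal{C}_{n-1} \) a maximal \( U \)-lacunary Borel subset
  of \( g_{n}\mathcal{C}' \setminus U\mathcal{C}_{n-1} \). Then
  \( \mathcal{C} = \bigcup_{n} \mathcal{C}_{n} \) is \( U \)-lacunary and
  \( U^{2}\mathcal{C} = \Omega \).

  Let \( V \) be a compact symmetric neighborhood of the identity with \( V^{2} \subseteq U \).
  Choose a Borel map \( \rho : \Omega \to \mathcal{C} \) such that
  \( \rho(\omega) \in U^{2}\omega \) for all \( \omega \), and \( \rho(\omega) = x \) whenever
  \( x \in \mathcal{C} \) and \( \omega \in Vx \). This map reduces the orbit equivalence relation
  to its restriction \( E_{\mathcal{C}} \) to \( \mathcal{C} \).

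  Exhaust \( \Gamma \) by compact symmetric neighborhoods \( K_{n} \) of the identity with
  \( K_{n}^{2} \subseteq K_{n+1} \). The relations \( G_{n}[x] = K_{n}x \cap \mathcal{C} \) form a
  filtration of \( E_{\mathcal{C}} \). Let \( m \) be a right Haar measure. By the F{\o}lner
  condition \cite{EmersonGreenleaf}, for each \( n \) and \( \epsilon > 0 \) there is a compact
  \( \Phi \subseteq \Gamma \) such that \( m(\Phi g \mathbin{\triangle} \Phi) < \epsilon\, m(\Phi) \)
  for all \( g \in K_{n} \). The vectors
  \[ p_{x}(z) = m\bigl(\{h \in \Phi : \rho(hx) = z\}\bigr)/m(\Phi) \]
  are supported in \( U^{2}\Phi x \) and witness uniform amenability. Theorem \ref{thm:main}
  applies.
\end{proof}

\subsection{Classification}
\label{sec:classification}

Let \( \Gamma \) be unimodular, with a fixed Haar measure \( m \). When the action is free, each
orbit carries the measure \( m_{\omega}(A) = m(\{g : g\omega \in A\}) \), which does not depend on
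the choice of \( \omega \) in the orbit. A \dfn{Lebesgue orbit equivalence} between two such
actions, possibly of different groups, is a Borel bijection of the phase spaces which takes orbits
onto orbits and preserves these measures.

\begin{lemma}[cf.\ {\cite[Section 4]{SlutskyLOE}}]
  \label{lem:loe-measures}
  A Lebesgue orbit equivalence induces a bijection between the sets of ergodic invariant
  probability measures.
\end{lemma}

\begin{proof}
  For a probability measure \( \mu \) on \( \Omega \), consider the measure
  \( \int \delta_{\omega} \times m_{\omega}\, d\mu(\omega) \) on the orbit equivalence relation.
  Identify this relation with \( \Omega \times \Gamma \). The measure becomes \( \mu \times m \),
  and the flip of the coordinates becomes \( (\omega, g) \mapsto (g\omega, g^{-1}) \). Since \( m \)
  is preserved by inversion, the flip preserves \( \mu \times m \) if and only if
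  \( g_{*}\mu = \mu \) for almost all \( g \). A conull subgroup is the whole group, so this is
  equivalent to the invariance of \( \mu \). Thus invariance is determined by the orbits and the
  measures on them, and ergodicity is determined by the orbits alone.
\end{proof}

\begin{theorem}
  \label{thm:loe}
  Let \( \Gamma_{1} \) and \( \Gamma_{2} \) be non-discrete unimodular amenable locally compact
  groups. Free non-smooth Borel actions \( \Gamma_{1} \acts \Omega_{1} \) and
  \( \Gamma_{2} \acts \Omega_{2} \) are Lebesgue orbit equivalent if and only if their sets of
  ergodic invariant probability measures have the same cardinality.
\end{theorem}

\begin{proof}
  Necessity is Lemma \ref{lem:loe-measures}. For sufficiency, we first show that any action
  \( \Gamma \acts \Omega \) as in the statement is Lebesgue orbit equivalent to a flow under the
  constant function \( 1 \). Since the action is not smooth, \( \Gamma \) is not compact, and all
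  orbits have infinite measure.

  Take \( \mathcal{C} \) and \( \rho \) from the proof of Theorem \ref{thm:lcsc}. The measure
  \( m_{x} \) on the fiber \( \rho^{-1}(x) \) is non-atomic, and its total mass \( f(x) \) lies
  between \( m(V) \) and \( m(U^{2}) \). By the parametrized isomorphism theorem for non-atomic
  measures \cite{Mauldin}, there is a Borel bijection
  \[ \Omega \to \{ (x,s) \in \mathcal{C} \times \mathbb{R} : 0 \le s < f(x) \} \]
  which takes each fiber \( \rho^{-1}(x) \), with its measure, onto \( \{x\} \times [0, f(x)) \) with
  the Lebesgue measure.

  We now cut these intervals and reassemble them, within orbits, into intervals of length one. Using
  binary expansions, write \( f = \sum_{n} 2^{-k_{n}} \chi_{A_{n}} \) with Borel
  \( A_{n} \subseteq \mathcal{C} \) and integers \( k_{n} \ge 0 \). The
  \( E_{\mathcal{C}} \)-classes which meet some \( A_{n} \) in a non-empty finite set form a Borel
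  set with a Borel transversal. Enumerate each of these classes in a Borel way, lay its intervals
  end to end, and cut the resulting half-line into unit intervals. On the remaining part, cut each
  interval \( [0, f(x)) \) into pieces of length \( 2^{-k_{n}} \), one for each \( n \) with
  \( x \in A_{n} \). Here the restriction of \( E_{\mathcal{C}} \) to \( A_{n} \) is aperiodic, so it
  has a Borel subrelation whose classes have exactly \( 2^{k_{n}} \) elements
  \cite[Proposition 7.4]{KechrisMiller}. The \( n \)th pieces over such a class form a unit interval.

  We have obtained a Borel bijection \( \Omega \to B \times [0,1) \) and a countable Borel
  equivalence relation \( F \) on \( B \), such that orbits go to the sets
  \( [b]_{F} \times [0,1) \), each with the product of the counting and Lebesgue measures. The
  relation \( F \) is aperiodic, because orbits have infinite measure. It is Borel bireducible with
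  \( E_{\mathcal{C}} \), so it is non-smooth, and it is hyperfinite by Theorem \ref{thm:lcsc} and
  \cite[Proposition 1.3]{JKL}. Hence \( F \) is generated by an aperiodic Borel automorphism
  \cite[Theorem 5.1]{DJK}, and our bijection is a Lebesgue orbit equivalence with the flow under the
  constant function \( 1 \) over this automorphism.

  The invariant probability measures of this flow are the products of \( F \)-invariant probability
  measures with the Lebesgue measure. By Lemma \ref{lem:loe-measures}, \( F \) has as many ergodic
  invariant probability measures as the original action.

  Apply this construction to both actions, obtaining \( F_{1} \) on \( B_{1} \) and \( F_{2} \) on
  \( B_{2} \). Aperiodic non-smooth hyperfinite relations with the same number of ergodic invariant
  probability measures are Borel isomorphic \cite[Theorem 9.1]{DJK}. The product of such an
  isomorphism with the identity map of \( [0,1) \) gives the required Lebesgue orbit equivalence.
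\end{proof}

\end{document}
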